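# Nearest Neighbor Search for the Earth Mover's Distance with Doubly Logarithmic Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a data structure for nearest neighbor search under the Earth Mover's Distance (EMD) between sets of $s$ vectors in $(\mathbb R^d,\ell_p)$, $p\in[1,2]$. For every constant $\epsilon>0$, it has approximation $O(\log\log s)$, query time $n^{\epsilon}\cdot\mathrm{poly}(sd)$, and preprocessing time near-linear in $n$. This improves exponentially on the $\tilde O(\log s)$ approximation of Jayaram, Waingarten and Zhang, which used space $n^{1+\epsilon}\cdot\mathrm{poly}(sd)$.

The main tool is a data-dependent partition in which a query can predict the bucket of its near neighbor. We construct it by perturbing the dataset so as to minimize a mutual information.

We also prove lower bounds for $p=1$ in the list-of-points model of hashing. In that model, approximation $\Omega(\log\log s)$ is necessary with near-linear space, and $\Omega(\log\log\log s)$ is necessary even with space $n^{1+\epsilon}$.

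## 1 Introduction

In the $(c,r)$-approximate near neighbor problem, we preprocess a set $P$ of $n$ points of a metric space. Given a query $q$ within distance $r$ of $P$, we must return, with probability at least $9/10$, a point of $P$ within distance $cr$ of $q$. Approximate nearest neighbor search reduces to this problem [HIM12]. We study it in the space $\mathsf{EMD}_s(\mathbb R^d,\ell_p)$ of multisets of $s$ vectors, with distance
$$\mathsf{EMD}(x,y)=\min_{\text{bijections }\pi:[s]\to[s]}\ \sum_{i=1}^s\|x_i-y_{\pi(i)}\|_p .$$

With query time $n^\epsilon\,\mathrm{poly}(sd)$, the embedding of Andoni, Indyk and Krauthgamer [AIK08] gives approximation $O(\log^2 s)$. Jayaram, Waingarten and Zhang [JWZ24] obtained $\tilde O(\log s)$ by data-dependent locality-sensitive hashing (LSH). To our knowledge this is the best previous bound. They also showed that LSH with constant collision probabilities cannot achieve $o(\log s)$. We show that nearest neighbor search can do exponentially better.

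**Theorem 1 (Main result; informal version of Theorem 6).** *For every constant $\epsilon>0$ and $p\in[1,2]$, near neighbor search in $\mathsf{EMD}_s(\mathbb R^d,\ell_p)$ can be solved with approximation $O(\log\log s)$, preprocessing time and space $n\cdot\mathrm{poly}(sd\log n)$, and query time $n^\epsilon\cdot\mathrm{poly}(sd)$.*

One might hope for a constant approximation. We show that hashing cannot provide it, and that $\log\log s$ is the right order in near-linear space.

**Theorem 2 (Informal version of Theorem 15).** *Consider list-of-points data structures for $\mathsf{EMD}_s(\mathbb R^d,\ell_1)$ that may depend on the distribution of the data and have query time $n^{\epsilon}\,\mathrm{poly}(sd)$, where $\epsilon<1/2$. Space $n\cdot\mathrm{poly}(sd\log n)$ requires approximation $\Omega(\log\log s)$. Space $n^{1+\epsilon}\,\mathrm{poly}(sd)$ requires approximation $\Omega(\log\log\log s)$.*

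These are bounds for a restricted model, not cell-probe bounds. For space $n^{1+\epsilon}$, we leave open the gap between $\log\log\log s$ and $\log\log s$.

### 1.1 Overview of Contributions and Techniques

**Predictable hashing.** Let $r=1$. We partition the dataset into buckets, each holding at most a $1/s$ fraction of it. A query computes a probability distribution over the buckets, and the bucket of its near neighbor should receive probability about $s^{-\rho}$. For approximation $c$ we achieve $\rho=O(\log\log s)/c$. These probabilities are not constant, so the lower bound of [JWZ24] does not apply.

**Step 1: Small diameter and a small ground set.** A data-independent hash in the style of [AIK08] reduces the diameter to $\mathrm{polylog}(s)$. Following [JWZ24], we then sample some data points and classify the others by their Chamfer distance to the sample. A point of large Chamfer distance contains unusual vectors, and we hash it by one of them. The other points can be moved onto a common ground set of $\mathrm{poly}(s)$ vectors.

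**Step 2: Revealing little information.** A point on this ground set is described by a flow from a fixed base point. After normalization, the flow is a distribution on an alphabet of $\mathrm{poly}(s)$ edges. EMD balls of increasing radii around $x$ thus become convex sets $K_0(x)\subseteq K_1(x)\subseteq\cdots$ of distributions. Let every data point choose $\pi_x\in K_j(x)$ so as to minimize the information $G_j$ that a letter drawn from $\pi_x$ reveals about a random $x$.

> **Key Idea 1.** For a spread-out dataset, $G_j$ stays between $1/\mathrm{polylog}(s)$ and $O(\log s)$. So among $O(\rho^{-1}\log\log s)$ radii there is one with $G_{j+2}\ge(1-\rho)G_j$.

> **Key Idea 2.** Let $m$ be the average of the $\pi_x$ at that radius. The query projects $m$ onto $K_{j+1}(q)$ in relative entropy. Since $K_j(x)\subseteq K_{j+1}(q)\subseteq K_{j+2}(x)$, the projection predicts the letter of $x$ with average loss at most $G_j-G_{j+2}\le\rho G_j$.

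**Step 3: From letters to buckets.** We repeat Step 2 on the posterior distribution until about $\log s$ bits have been revealed. Sampled transcripts of this process become the buckets.

### 1.2 Other Related Work

**Nearest neighbor search.** Indyk [I01] used a growth argument on nested sets to obtain approximation $O(\log\log d)$ for $\ell_\infty^d$. Naor's average John theorem [N21] and the cell-probe data structure of [ANNRW18] replace a distortion by its logarithm, and they motivated our approach. Bao et al. [BBM+24] and Andoni and Shekel Nosatzki [AN25] bypassed embedding barriers for other metrics; the former also ask about sublogarithmic approximation for average-distortion sketches of EMD. For planar EMD, see [ABIW09]. Panigrahy [P06] used entropy bounds to obtain near-linear space by probing many buckets.

**Information theory.** The quantity $G_j$ is a rate–distortion function, and Key Idea 2 rests on Csiszár's Pythagorean inequality [Cs75]. Our rounding step is a discrete variant of the Poisson matching lemma of Li and Anantharam [LA21]. Dubiner [D10] studied bucketing of random data through information inequalities.

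## 2 Preliminaries

**Notation.** A *point* is a multiset of $s$ vectors, called its *elements*. As in [JWZ24], it suffices to treat $p=1$, since $\ell_p^d$ embeds linearly into $\ell_1^{O(d)}$ with constant distortion [JS82]. Outside Section 8 we rescale so that $r=1$. A *close pair* $(x,q)$ consists of a dataset point $x$ and any point $q$ with $\mathsf{EMD}(x,q)\le1$.

We use integer parameters $S\ge s$ and $J$, and set
$$L=\lceil\ln S\rceil,\qquad \Lambda=\frac{L\ln L}{J},\qquad D=18L^4 .$$
We assume $C_0\le J\le L$ for a large absolute constant $C_0$. In particular, $S$ is large and $\Lambda\ge\ln L$.

Arithmetic has unit cost, and $d$ also bounds the bit length of input coordinates. Random functions on infinite domains are sampled lazily and stored in dictionaries.

**Transport norm.** For a finitely supported signed measure $\xi$ of total mass zero, let $\|\xi\|$ be the least cost of a flow with demands $\xi$. The flow may be taken on the complete graph over any finite set containing the support. This is a norm, and $\mathsf{EMD}(x,y)=\|x-y\|$ when points are viewed as counting measures.

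**Grids.** In a uniformly shifted grid of side $t$, two vectors $a,b$ satisfy
$$\Pr[\text{different cells}]\le\|a-b\|_1/t,\qquad \Pr[\text{same cell}]\le e^{-\|a-b\|_1/t}.\tag{1}$$

**Relative entropy.** Write $\mathrm{KL}(\pi\|m)=\sum_\omega\pi(\omega)\ln(\pi(\omega)/m(\omega))$. Given a probability vector $w$ and distributions $\pi_x$ on $M$ letters, put
$$\bar\pi=\sum_xw_x\pi_x,\qquad \mathcal I(w,\pi)=\sum_xw_x\mathrm{KL}(\pi_x\|\bar\pi).$$
This mutual information lies in $[0,\ln M]$ and is convex in $(\pi_x)_x$. For every $m$,
$$\sum_xw_x\mathrm{KL}(\pi_x\|m)=\mathcal I(w,\pi)+\mathrm{KL}(\bar\pi\|m)\ge\mathcal I(w,\pi).\tag{2}$$

**Convex minimization** [J13, Theorem 2]. Let $f$ be smooth and convex on a polytope $K$. Suppose that $t\mapsto f((1-t)v+tv')$ has second derivative at most $C$ on $[0,1]$, for all $v,v'\in K$. The Frank–Wolfe method uses $O(1+C/\eta)$ approximate linear optimizations over $K$ to find $v\in K$ with
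$$\langle\nabla f(v),v'-v\rangle\ge-\eta\qquad\text{for all }v'\in K.\tag{3}$$
We call $v$ an *$\eta$-minimizer*. By convexity, $f(v)\le\min_Kf+\eta$.

## 3 Nearest Neighbors and Predictable Hashing

**Definition 3 (Split).** A *split* of an $n$-point set $P$ consists of pivots $Y\subseteq P$, a map $h:P\to U\cup\{*\}$, and, for every point $q$, a *prediction* $Q_q\in\mathbb R_{\ge0}^U$ of total mass at most $1$. We require:

- **Buckets are small:** $|h^{-1}(u)|\le n/S$ for every $u\in U$.
- **Other points are near pivots:** if $h(x)=*$, then $\mathsf{EMD}(x,Y)\le7J$.

A *partial split* may also leave points unplaced, written $h(x)=\bot$. Put $\mathrm{cost}(x,q)=\ln(1/Q_q(h(x)))$ if $h(x)\in U$, and $\mathrm{cost}(x,q)=0$ otherwise.

A random (partial) split is *efficient* if $|Y|,|U|\le\mathrm{poly}(S)$, it can be sampled in time $n\cdot\mathrm{poly}(Sd\log n)$, and $Q_q$ can then be computed in time $\mathrm{poly}(Sd\log n)$. It is *$\rho$-predictable* if $\mathbf E\,\mathrm{cost}(x,q)\le\rho\ln S$ for every close pair.

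**Theorem 4 (Hashing to near neighbors).** *Suppose every finite set has an efficient $\rho$-predictable split. Then the near neighbor problem can be solved with approximation $7J+1$, preprocessing time $n\cdot\mathrm{poly}(Sd\log n)$, and query time $n^{10\rho}\cdot\mathrm{poly}(Sd\log n)$.*

The proof is in Section 9. Our main technical result is the following.

**Theorem 5 (Predictable hashing for EMD).** *Every finite subset of $\mathsf{EMD}_s(\mathbb R^d,\ell_1)$ has an efficient $\rho$-predictable split with $\rho=O(\ln L/J)$.*

Take $J=\Theta(\epsilon^{-1}\ln L)$, so that $10\rho\le\epsilon/2$. The condition $J\le L$ holds for $S=\max\{s,\lceil(2/\epsilon)^{C/\epsilon}\rceil\}$ with a large constant $C$. Theorems 4 and 5 then give the main result.

**Theorem 6 (Near neighbor search for EMD).** *For $\epsilon\in(0,1)$, $p\in[1,2]$, $s\ge4$ and $r>0$, the $(c,r)$-approximate near neighbor problem in $\mathsf{EMD}_s(\mathbb R^d,\ell_p)$ can be solved with*
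$$c=O\big(\epsilon^{-1}(\log\log s+\log(1/\epsilon))\big),$$
*preprocessing time and space $n\cdot\mathrm{poly}(sd\log n)$, and query time $n^\epsilon\cdot\mathrm{poly}(sd)$. The degrees of the polynomials are absolute constants; their coefficients depend on $\epsilon$.*

## 4 Predictable Hashing for EMD

### 4.1 Reduction to Average Guarantees and Small Diameter

Call an efficient random partial split *$\alpha$-good* if its sampler also outputs *charges* $z(x)\in[0,\mathrm{poly}(S)]$ such that:

1. $\mathbf E\,\mathrm{cost}(x,q)\le\mathbf E z(x)$ for every close pair;
2. $\frac1n\sum_x\mathbf Ez(x)=O(\Lambda)$;
3. $\frac1n\sum_x\Pr[h(x)\ne\bot]\ge\alpha$.

Charges let us recognize the well-served points without knowing the query.

**Lemma 7.** *If every finite set has a $\frac19$-good partial split, then Theorem 5 holds.*

*Proof.* If $n<S$, make every point a pivot. Otherwise we proceed in $R=O(L)$ rounds. Let $\alpha=1/9$, let $\Lambda'\ge1$ be the bound in property 2, and let $Z\ge1$ bound all charges.

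In each round, consider the good partial split of the remaining points. Put $\alpha_x=\Pr[h(x)\neq\bot]$ and $\zeta_x=\mathbf Ez(x)$. Call $x$

- *strong* if $\alpha_x\ge\alpha/2$ and $\zeta_x\le4\Lambda'/\alpha$;
- *weak* if $\alpha_x<\alpha/4$ or $\zeta_x>8\Lambda'/\alpha$.

By averaging, at least an $\alpha/4$ fraction of the points are strong. Using $\mathrm{poly}(S)$ trial runs and Hoeffding's inequality, we mark points so that each strong point is marked, and each weak point is unmarked, except with probability $1/(2RZ)$. We then draw a fresh partial split and keep its pivots. Marked points with $h(x)\ne\bot$ keep their values and leave. Different rounds use disjoint bucket names.

Each round removes a constant fraction of the points in expectation. We choose $R$ so that at most $n/S^2$ points are left in expectation. If at most $n/S$ are left, which has probability at least $1-1/S$, they form one bucket. Otherwise we cut them into at most $2S$ buckets of size at most $n/S$.

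The final prediction gives weight $1/(3R)$ to each round's prediction and $1/3$ to the first leftover bucket. It spreads $1/3$ uniformly over the other leftover buckets.

Fix a close pair $(x,q)$. The weights of the rounds and the leftover buckets contribute $O(\ln L)$ to the expected cost. Rounds in which $x$ is weak but marked contribute at most $R\cdot Z/(2RZ)<1$. Conditioned on $x$ being marked and not weak in a round, that round contributes at most
$$\zeta_x\le(32\Lambda'/\alpha^2)\,\alpha_x,$$
and $\alpha_x$ is the conditional probability that $x$ leaves. Since $x$ leaves at most once, these rounds contribute at most $32\Lambda'/\alpha^2$ together. The total is $O(\Lambda)$. ∎

The next lemma uses the grid embeddings of [Ch02, IT03, AIK08].

**Lemma 8.** *If every finite set of diameter at most $D$ has a $\frac18$-good partial split, then every finite set has a $\frac19$-good one.*

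*Proof.* We first construct a random bit $\varphi(x)$. Let $t_i=2^i/s$, and let $\ell=O(L)$ be least with $t_\ell\ge L^3$. Take nested grids of sides $t_0,\dots,t_\ell$ with a common uniform shift. The *tokens* of $x$ are the triples $(i,C,k)$ where $C$ is a level-$i$ cell and $1\le k\le|x\cap C|$. Give each possible level-$i$ token an independent bit of mean $t_i/(2t_\ell)$. Let $\varphi(x)$ be the parity of the bits of the tokens of $x$.

Let $\Delta_i$ count the level-$i$ tokens belonging to exactly one of $x,y$, and put $X=\sum_it_i\Delta_i/t_\ell$. Given the grids,
$$\Pr[\varphi(x)\ne\varphi(y)]=\tfrac12\Big(1-\prod_i(1-t_i/t_\ell)^{\Delta_i}\Big)\in\Big[\tfrac12(1-e^{-X}),\ \tfrac12X\Big].$$
If $\mathsf{EMD}(x,y)\le1$, then (1) gives $\mathbf E[t_i\Delta_i]\le2$. So the bits differ with probability $O(L^{-2})$.

For arbitrary $x,y$, with probability at least $1-s^2(\ell+1)e^{-3L}\ge0.9$, any $a\in x$ and $b\in y$ sharing a level-$i$ cell are within distance $3Lt_i$. Suppose this holds and $X<1$, so that $\Delta_\ell=0$. Match elements greedily within cells, from the finest level upward. At most $\Delta_{i-1}/2$ pairs are matched at level $i\ge1$, and hence
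$$\mathsf{EMD}(x,y)\le3L(st_0+t_\ell X)\le9L^4=D/2.$$
Points at distance more than $D/2$ therefore get different bits with probability at least $0.45(1-1/e)>1/4$.

Partition $P$ into classes using $8L$ independent bits. Points at distance more than $D/2$ share a class with probability at most $(3/4)^{8L}\le S^{-2}$. Each class of size at most $n/S$ becomes a bucket. In each larger class, choose a uniformly random center and leave unplaced the points farther than $D/2$ from it. Apply the hypothesis to the rest of the class. The expected number of points discarded in this way is at most $n^2\cdot S^{-2}\cdot S/n=n/S$, and $\frac18(1-1/S)\ge\frac19$.

The query gives weight $1/2$ to its own class and spreads $1/2$ uniformly over all $2^{8L}$ classes. It multiplies these weights by the predictions inside the classes. A close pair is separated with probability $O(1/L)$, so the extra expected cost is $O(1)$. We add this constant to every charge. ∎

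### 4.2 Three Ingredients

From now on $P$ has diameter at most $D$. Let $Y$ consist of $S^3$ independent uniform samples from $P$, and let $\Omega$ be the set of their elements. Define
$$\kappa(a)=\min_{b\in\Omega}\|a-b\|_1,\qquad\mathrm{Ch}(x)=\sum_{a\in x}\kappa(a).$$
The Chamfer distance $\mathrm{Ch}$ is $1$-Lipschitz with respect to EMD, and is at most $D$ on $P$.

Set $h(x)=*$ if $\mathsf{EMD}(x,Y)\le7J$. Divide the other points into $P_{\rm far}$, where $\mathrm{Ch}(x)>J$, and $P_{\rm near}$, where $\mathrm{Ch}(x)\le J$. Both parts are handled through the following object.

**Definition 9 (Filter family).** A *filter family* for $P'\subseteq P$ consists of an integer $N\le\mathrm{poly}(S)$ and a random object $u$ that determines:

- weights $W_x\in[0,N]$ with $\mathbf EW_x=1$, for $x\in P'$;
- weights $V_q>0$ with $\mathbf EV_q=1$, for all points $q$;
- a set $F\subseteq\{x:W_x\ge1\}$ with $|F|\le n/S$.

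Drawing $u$ and computing $F$ and all $W_x$ must take time $n\cdot\mathrm{poly}(Sd\log n)$. Computing $V_q$ afterwards must take time $\mathrm{poly}(Sd\log n)$. The *yield* and *divergence* are
$$\mathrm{yield}=\frac1n\sum_{x\in P'}\mathbf E[W_x\mathbf 1_{x\in F}],\qquad\mathrm{div}(x,q)=\mathbf E\Big[W_x\ln\frac{W_x}{V_q}\Big].$$

**Lemma 10 (Ingredient 1).** *From a filter family one can efficiently sample buckets of size at most $n/S$, together with predictions, such that for all $x\in P'$ and all $q$,*
$$\Pr[h(x)\ne\bot]\ge\tfrac14\mathbf E[W_x\mathbf 1_{x\in F}],\qquad\mathbf E\,\mathrm{cost}(x,q)\le\mathrm{div}(x,q)+O(\ln L).$$

**Lemma 11 (Ingredient 2).** *Given $Y$, one can sample a filter family for $P_{\rm far}$ in which every close pair has expected divergence $O(\Lambda)$. Averaged also over $Y$, its yield is at least $\mathbf E|P_{\rm far}|/n-1/J-2/S$.*

**Lemma 12 (Ingredient 3).** *Given $Y$, there is a filter family for $P_{\rm near}$ whose sampler also outputs charges $z(x)\in[0,\mathrm{poly}(S)]$. They satisfy $\mathrm{div}(x,q)\le\mathbf Ez(x)$ for every close pair, and $\frac1n\sum_x\mathbf Ez(x)=O(\Lambda)$. Averaged over $Y$, the yield is at least $\mathbf E|P_{\rm near}|/n-1/5-200/S$.*

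### 4.3 Proof of Theorem 5 Assuming Lemmas 10–12

Apply Lemma 10 to both families, and give each prediction weight $1/2$. Charge $O(\Lambda)$ to each point of $P_{\rm far}$. On $P_{\rm near}$, use the charges of Lemma 12 plus $O(\ln L)$. Properties 1 and 2 of a good partial split follow. The expected fraction of placed points, including those with $h(x)=*$, is at least
$$\tfrac14\big(1-\tfrac15-\tfrac1J-\tfrac{202}S\big)\ge\tfrac18.$$
Lemmas 8 and 7 complete the proof. ∎

## 5 Ingredient 1: Rounding Filters and Proof of Lemma 10

Draw $u_1,\dots,u_N$ independently. Say that $x$ *accepts* $i$ if $x\in F(u_i)$ and $i\le W_x(u_i)$. Let $h(x)$ be the first accepted index, or $\bot$ if there is none. Bucket $i$ lies in $F(u_i)$, so it is small. Let $Q_q(i)$ be proportional to $V_q(u_i)/i$, with total mass $1$.

The acceptance events are independent. Their probabilities sum to
$$\beta=\mathbf E[\lfloor W_x\rfloor\mathbf 1_{x\in F}]\in\big[\tfrac12\mathbf E[W_x\mathbf 1_{x\in F}],\,1\big].$$
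So $x$ is placed with probability at least $1-e^{-\beta}\ge\beta/2$.

For the cost, write $1/Q_q(i)=1+iZ_i/V_q(u_i)$, where $Z_i=\sum_{j\ne i}V_q(u_j)/j$. The variable $Z_i$ is independent of $u_i$ and has mean at most $H=1+\ln N$. By Jensen's inequality in $Z_i$,
$$\mathbf E\,\mathrm{cost}(x,q)\le\sum_i\mathbf E\Big[\mathbf 1_{i\le W_x}\ln\Big(1+\frac{HW_x}{V_q}\Big)\Big]\le\ln(1+H)+\mathbf E\Big[W_x\ln^+\frac{W_x}{V_q}\Big],$$
where $\ln^+=\max\{\ln,0\}$. Since $W\ln^+(W/V)\le W\ln(W/V)+V$, the last term is at most $\mathrm{div}(x,q)+1$. ∎

## 6 Ingredient 2: Points Far from the Sample and Proof of Lemma 11

**Construction.** Let $\mathcal T$ be the set of scales $2^i/s\le D$ with $i\ge0$, so $|\mathcal T|=O(L)$. For an element $a$ of a dataset point, let $t(a)$ be the largest scale not exceeding $\max\{\kappa(a),1/s\}$. Then $t(a)>\kappa(a)/2$.

Put $k=12L$. For each $t\in\mathcal T$, sample a map $f_t:\mathbb R^d\to\{0,1\}^k$ as follows. Each output bit uses an independently shifted grid of side $t$ whose cells are labeled by independent fair bits.

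We define two distributions on $\mathcal U=\mathcal T\times\{0,1\}^k$.

- For $x=\{a_1,\dots,a_s\}\in P_{\rm far}$, the distribution $\nu_x$ picks $i$ with probability $\alpha_i=\kappa(a_i)/\mathrm{Ch}(x)$. It outputs $(t(a_i),f_{t(a_i)}(a_i))$.
- For $q=\{b_1,\dots,b_s\}$, the distribution $\sigma_q$ picks $i$ with probability $\beta_i=(\kappa(b_i)+1/s)/(\mathrm{Ch}(q)+1)$, and picks a uniform $t\in\mathcal T$. It outputs $(t,f_t(b_i))$ with each bit flipped independently with probability $1/L$.

Let $u$ be uniform in $\mathcal U$, and put $N=|\mathcal U|$, $W_x=N\nu_x(u)$ and $V_q=N\sigma_q(u)$. Call $u=(t,v)$ *heavy* if more than $n/S$ points of $P$ have an element in $f_t^{-1}(v)$. Let $F=\emptyset$ if $u$ is heavy, and $F=\{x:W_x\ge1\}$ otherwise.

**Divergence.** For a close pair, order the elements so that $\delta_i=\|a_i-b_i\|_1$ satisfy $\sum_i\delta_i\le1$. Let $d_i$ be the Hamming distance between $f_{t(a_i)}(a_i)$ and $f_{t(a_i)}(b_i)$. Including the index $i$ in the output can only increase relative entropy. Therefore
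$$\mathrm{div}(x,q)=\mathrm{KL}(\nu_x\|\sigma_q)\le\mathrm{KL}(\alpha\|\beta)+\ln|\mathcal T|+\ln L\sum_i\alpha_id_i+k\ln\frac1{1-1/L}.$$
The last term is $O(1)$. By (1), $\mathbf Ed_i\le k\delta_i/(2t(a_i))$, so $\sum_i\alpha_i\mathbf Ed_i\le k/J$.

To bound the first term, note that $\mathrm{Ch}(q)+1\le2\,\mathrm{Ch}(x)$. If $\kappa(a_i)\ge2\delta_i$, then $\kappa(b_i)\ge\kappa(a_i)/2$ and $\alpha_i/\beta_i\le4$. The other indices have total $\alpha$-mass at most $2/J$. They have $\kappa(a_i)\le2$, and so $\alpha_i/\beta_i\le4s$. Hence $\mathrm{KL}(\alpha\|\beta)\le\ln4+2L/J$, and the expected divergence is $O(\Lambda)$.

**Yield.** Fix $x\in P$ and $a\in x$. A fresh sample from $P$ comes strictly closer to $a$ than all $S^3$ pivots with probability at most $S^{-3}$, by symmetry. So the fraction of dataset points having an element at distance less than $\kappa(a)$ from $a$ has expectation at most $S^{-3}$.

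If $\kappa(a)\ge1/s$, then $t(a)\le\kappa(a)$. An element at distance at least $\kappa(a)$ then collides with $a$ under $f_{t(a)}$ with probability at most $((1+e^{-1})/2)^k\le S^{-4}$. By Markov's inequality,
$$\Pr\big[\kappa(a)\ge1/s\text{ and }(t(a),f_{t(a)}(a))\text{ is heavy}\big]\le S(S^{-3}+sS^{-4})\le2S^{-2}.$$
With probability at least $1-2/S$, this happens for no $a\in x$.

If $x\in P_{\rm far}$, the elements with $\kappa(a_i)\ge1/s$ carry $\alpha$-mass at least $1-1/J$, and each has $\alpha_i\ge1/(sD)\ge1/N$. On the event above, it follows that $\mathbf E_u[W_x\mathbf 1_{x\in F}]\ge1-1/J$. Averaging over $x$ proves the lemma. ∎

## 7 Ingredient 3: Information Minimization and Proof of Lemma 12

### 7.1 Balls as Convex Sets of Distributions

Let $\Sigma=\Omega\times\Omega$ and $M=|\Sigma|\le S^8$. For a letter $\omega=(a,b)$, let $e_\omega=(\delta_a-\delta_b)/\|a-b\|_1$, where $\delta_a$ is the unit mass at $a$. Set $e_{(a,a)}=0$. Then $\|e_\omega\|\le1$ and $\sum_\omega e_\omega=0$.

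Let $\Delta$ be the set of distributions on $\Sigma$ whose entries are all at least $1/(2M)$. Fix a pivot $y_0$ and put $B=D+J$. For $\pi\in\Delta$ and any point $x$, define
$$\Gamma(\pi)=y_0+2B\sum_\omega\pi(\omega)e_\omega,\qquad K_j(x)=\{\pi\in\Delta:\|\Gamma(\pi)-x\|\le J+j\}.$$
These polytopes increase with $j$. Linear optimization over $K_j(x)$ is a linear program with $\mathrm{poly}(S)$ variables and constraints, using flow variables on $\Omega\cup x$.

**Claim 13.**

1. *$K_0(x)\ne\emptyset$ for $x\in P_{\rm near}$.*
2. *If $\mathsf{EMD}(x,q)\le1$, then $K_j(x)\subseteq K_{j+1}(q)\subseteq K_{j+2}(x)$.*
3. *If $\mathsf{EMD}(x,x')>7J$, $\pi\in K_{2J}(x)$ and $\pi'\in K_{2J}(x')$, then $\|\pi-\pi'\|_1\ge1/B$.*

*Proof.* Move each element of $x$ to its nearest vector in $\Omega$, obtaining $\hat x$. Then $\|\hat x-x\|\le J$ and $\|\hat x-y_0\|\le B$. An optimal matching gives $\hat x-y_0=B\sum_\omega\lambda(\omega)e_\omega$ for a distribution $\lambda$, where any unused mass is put on a letter $(a,a)$. The average of $\lambda$ and the uniform distribution lies in $\Delta$, and $\Gamma$ maps it to $\hat x$. This proves part 1.

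Part 2 is the triangle inequality. Part 3 follows from $J<\|\Gamma(\pi)-\Gamma(\pi')\|\le2B\|\pi-\pi'\|_1$. ∎

### 7.2 Predicting One Letter

Call a distribution $w$ on $P_{\rm near}$ *spread* if two independent samples from it are at distance more than $7J$ with probability at least $1/2$. Set
$$\iota=\frac1{32B^2},\qquad\theta=\frac{\ln(1+8L/\iota)}J=O\Big(\frac{\ln L}J\Big).$$

**Lemma 14.** *Given any distribution $w$ on $P_{\rm near}$, one can compute in time $n\cdot\mathrm{poly}(Sd)$ distributions $\pi_x\in\Delta$ and numbers $0\le\gamma(x)\le O(L)$ for $x$ in its support. One also obtains a rule $q\mapsto\sigma_q\in\Delta$ that can be evaluated in time $\mathrm{poly}(Sd)$. With $I=\mathcal I(w,\pi)$:*

- *(a) $\mathrm{KL}(\pi_x\|\sigma_q)\le\gamma(x)$ for every close pair $(x,q)$ with $w_x>0$;*
- *(b) $\sum_xw_x\gamma(x)\le\theta(I+4\iota)$;*
- *(c) $I\ge\iota$ if $w$ is spread.*

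*Proof.* Let $\eta=\theta\iota$, and define
$$G_j=\min\{\mathcal I(w,\pi):\pi_x\in K_j(x)\text{ for all }x\}.$$
For $j=0,2,\dots,2J$, compute an $\eta$-minimizer, and call its value $I_j$. All these values lie in $[0,8L]$. So the $J$ ratios $(I_j+\iota)/(I_{j+2}+\iota)$ have product at most $e^{\theta J}$. Choose $j$ whose ratio is at most $e^\theta$. Then
$$I_j-I_{j+2}\le\theta(I_j+\iota).\tag{4}$$

Let $(\pi_x)$ be the solution for this $j$, so that $I=I_j$, and let $m=\sum_xw_x\pi_x\in\Delta$. Let $\pi'_x$ be an $\eta$-minimizer of $\mathrm{KL}(\cdot\|m)$ on $K_{j+2}(x)$, and set
$$\gamma(x)=\mathrm{KL}(\pi_x\|m)-\mathrm{KL}(\pi'_x\|m)+2\eta.$$
This lies in $[0,\ln(2M)+2\eta]$, because $\pi_x\in K_{j+2}(x)$. Let $\sigma_q$ be an $\eta$-minimizer of $\mathrm{KL}(\cdot\|m)$ on $K_{j+1}(q)$. If that set is empty, let $\sigma_q=m$.

(a) Since $\pi_x\in K_{j+1}(q)$, inequality (3) gives
$$\begin{aligned}\mathrm{KL}(\pi_x\|\sigma_q)&=\mathrm{KL}(\pi_x\|m)-\mathrm{KL}(\sigma_q\|m)-\big\langle\ln(\sigma_q/m),\,\pi_x-\sigma_q\big\rangle\\&\le\mathrm{KL}(\pi_x\|m)-\mathrm{KL}(\sigma_q\|m)+\eta.\end{aligned}$$
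Since $\sigma_q\in K_{j+2}(x)$, we also have $\mathrm{KL}(\sigma_q\|m)\ge\mathrm{KL}(\pi_x'\|m)-\eta$. These two bounds give (a).

(b) By (2), $\sum_xw_x\mathrm{KL}(\pi'_x\|m)\ge G_{j+2}\ge I_{j+2}-\eta$. So $\sum_xw_x\gamma(x)\le I_j-I_{j+2}+3\eta$, and (4) applies.

(c) For independent $x,x'\sim w$, Claim 13 gives $\mathbf E\|\pi_x-\pi_{x'}\|_1\ge1/(2B)$. Hence $\mathbf E\|\pi_x-m\|_1\ge1/(4B)$. Pinsker's inequality gives $I\ge\frac12(4B)^{-2}=\iota$.

For the running time, the second derivative of negative entropy along a segment in $\Delta$ is at most $4M$. The same bound holds for $\mathrm{KL}(\cdot\|m)$. It also holds for $\mathcal I(w,\cdot)$, which is an average of negative entropies plus a concave function. So each minimization takes $\mathrm{poly}(S)$ Frank–Wolfe iterations, regardless of $n$. Linear optimization over $\prod_xK_j(x)$ separates into one small linear program for each $x$. The query needs only $m$, $j$ and the pivots. ∎

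### 7.3 The Filter Family

Let $N=2MS$ and $T=\lceil100\ln N/\iota\rceil=\mathrm{poly}(L)$. Start with $W_x^0=V_q^0=1$. At step $t=1,\dots,T$, call $x\in P_{\rm near}$ *active* if $W_x^{t-1}<S$, and do the following.

1. Apply Lemma 14 to the distribution $w_x\propto W_x^{t-1}$ on the active points. This gives $\pi_x^t,\sigma_q^t,\gamma_t,I_t$, and the mean $m_t=\sum_xw_x\pi^t_x$.
2. Draw a letter $\omega_t\sim m_t$.
3. For active $x$ and all $q$, set
$$W_x^t=W_x^{t-1}\frac{\pi_x^t(\omega_t)}{m_t(\omega_t)},\qquad V_q^t=V_q^{t-1}\frac{\sigma_q^t(\omega_t)}{m_t(\omega_t)}.$$
Inactive points keep their weights.

If no point is active, the step changes nothing and $I_t=0$. The object $u$ records the letters and the query rules. Define
$$W_x=W_x^T,\qquad V_q=\frac1T\sum_{t=1}^TV_q^t,\qquad F=\{x:W_x\ge S\},$$
$$z(x)=\ln T+\sum_{t:\,x\text{ active}}W_x^{t-1}\gamma_t(x).$$

Both $W^t_x$ and $V^t_q$ are martingales of mean $1$, and $W_x\le N$ because $m_t\in\Delta$. By the definition of $m_t$, each step preserves $\sum_xW_x^t=|P_{\rm near}|$, whichever letter is drawn. Hence $|F|\le n/S$, and we have a filter family.

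**Divergence.** Let $\mathbf E_x$ denote expectation under the law of $u$ reweighted by $W_x$. Under this law, while $x$ is active, $\omega_t$ has conditional distribution $\pi_x^t$. Let $\tau$ be the last step at which $x$ is active. Then $W_x=W_x^\tau$ and $V_q\ge V_q^\tau/T$. The event $t\le\tau$ is determined before step $t$. So for a close pair, Lemma 14(a) gives
$$\mathrm{div}(x,q)=\mathbf E_x\ln\frac{W_x}{V_q}\le\ln T+\mathbf E_x\sum_{t\le\tau}\mathrm{KL}(\pi_x^t\|\sigma_q^t)\le\ln T+\mathbf E_x\sum_{t\le\tau}\gamma_t(x)=\mathbf Ez(x).$$

**Charges.** The same calculation shows that
$$\mathbf E\sum_{t:\,x\text{ active}}W_x^{t-1}\,\mathrm{KL}(\pi_x^t\|m_t)=\mathbf E_x\ln W_x\le\ln N.$$
For $t\le T+1$, let $A_t=\frac1n\sum_xW_x^{t-1}\mathbf 1\{W_x^{t-1}<S\}$ be the active mass. It is at most $1$ and nonincreasing in $t$. Averaging the last display over $x$ gives
$$\mathbf E\sum_{t=1}^TA_tI_t\le\ln N.\tag{5}$$
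By Lemma 14(b),
$$\frac1n\sum_x\mathbf Ez(x)\le\ln T+\theta(\ln N+4\iota T)=O(\ln L+\theta L)=O(\Lambda).$$

**Yield.** The yield equals $|P_{\rm near}|/n-\mathbf EA_{T+1}$. Let $\chi$ be the fraction of pairs $(x,x')\in P^2$ with
$$\mathsf{EMD}(x,x')\le7J<\mathsf{EMD}(x,Y).$$
A ball containing a $\beta$ fraction of $P$ misses $Y$ with probability $(1-\beta)^{S^3}$. So $\mathbf E\chi\le\max_\beta\beta(1-\beta)^{S^3}\le S^{-3}$. Except with probability $200/S$, we therefore have $\chi\le1/(200S^2)$. Fix such a $Y$.

If $A_t\ge1/10$, then $w_x\le10S/n$ at step $t$. Two samples from $w$ are then within distance $7J$ with probability at most $100S^2\chi\le1/2$. So $w$ is spread, and $I_t\ge\iota$.

Consequently, $A_{T+1}\ge1/10$ implies $\sum_tA_tI_t\ge T\iota/10\ge10\ln N$. By (5), this has probability at most $1/10$. Hence $\mathbf EA_{T+1}\le1/5$ for such $Y$, which proves Lemma 12. ∎

## 8 Lower Bounds for Hashing

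Notation in this section is independent of Sections 4–7. An *instance* is a law $\mathbb P$ on pairs at distance at most $r$, with both marginals equal to $\mu$. The dataset consists of $n$ independent samples from $\mu$. The query is generated from one of them according to $\mathbb P$.

A *list-of-points* structure [ALRW17] is a possibly random finite family of pairs of sets $(A_i,B_i)$. List $i$ stores the data points in $A_i$, and is scanned by the queries in $B_i$. With probability at least $2/3$, some scanned list must contain a point within distance $cr$ of the query. The expected number of copies of a point and the query cost are
$$\mathsf R=\mathbf E\sum_i\mu(A_i),\qquad\mathsf T=\mathbf E\sum_i\mu(B_i)\big(1+(n-1)\mu(A_i)\big).$$
We allow the family to depend on $\mathbb P$, but not on the sampled dataset. Some restriction is needed to exclude the Voronoi diagram. The lower bound of [JWZ24] similarly concerns hash families adapted to a distribution.

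**Theorem 15.** *For every $\eta\in(0,1)$ there is $\gamma>0$ such that the following holds for all large $s$ and all $2\le n\le2^{s^{1/3}}$. In each case below, there is an instance in $\mathsf{EMD}_s(\mathbb R^s,\ell_1)$ on which every list-of-points structure satisfies*
$$\mathsf T\ge\tfrac18\,n^{1-\eta}(4\mathsf R)^{-\lambda}.$$

- *(a) $c\le\gamma\log\log s$ and $\lambda=\ln s$.*
- *(b) $c\le\gamma\log\log\log s$ and $\lambda=1+\eta$.*

Theorem 2 follows by taking $\eta$ small and $n\ge2^{\log^3s}$ in this range, so that $\mathrm{poly}(s)^{\ln s}=n^{o(1)}$. We may assume that $c$ is a positive integer.

### 8.1 Reduction to a Gadget

**Lemma 16.** *Suppose two independent samples from $\mu$ are within distance $cr$ with probability at most $1/(10n)$. Suppose also that for all $A,B$ with $\mu(A)>0$,*
$$\mu(B)\ge\mu(A)^\eta\big(\mathbb P(A\times B)/\mu(A)\big)^\lambda.\tag{6}$$
*Then $\mathsf T\ge\frac18n^{1-\eta}(4\mathsf R)^{-\lambda}$.*

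*Proof.* Correctness implies $\mathbf E\sum_i\mathbb P(A_i\times B_i)\ge1/2$. Lists with $\mathbb P(A_i\times B_i)\le\mu(A_i)/(4\mathsf R)$ contribute at most $1/4$ to this sum. So the other lists satisfy $\mathbf E\sum\mu(A_i)\ge1/4$. By (6) and the inequality $1+z\ge z^{1-\eta}$, each of them contributes at least $(4\mathsf R)^{-\lambda}(n-1)^{1-\eta}\mu(A_i)$ to $\mathsf T$. ∎

A *gadget* consists of a law $\mathbb P_0$ on pairs of labels, with equal marginals $\mu_0$, and an $s_0$-element set $F_v\subset\ell_1^{d_0}$ for each label $v$. We require $s_0,d_0\le\sqrt s$, and:

- $\mathsf{EMD}(F_v,F_{v'})\le s_0$ on the support of $\mathbb P_0$;
- for independent $v,v'\sim\mu_0$, with probability at least $3/4$, all distances between $F_v$ and $F_{v'}$ exceed $2c$.

To obtain an instance, take $t=\lfloor\sqrt s\rfloor$ independent copies. Place them at heights $3c,6c,\dots$ in a new coordinate, pad to size $s$ with copies of the origin, and let $r=ts_0$. For independent points, at least $t/2$ copies are separated except with probability $e^{-t/8}\le1/(10n)$. In that case their distance exceeds $cr$. It remains to construct gadgets for which $\mathbb P_0^{\otimes t}$ satisfies (6).

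Both gadgets use quotients, as in [KN06, AIK08]. We take a finite abelian group $\hat G$ with an invariant metric embedded in $\ell_1$, and a surjective homomorphism $\varphi:\hat G\to G$. We set $F_v=\varphi^{-1}(v)$. Translation by any $z$ with $\varphi(z)=v'-v$ matches $F_v$ to $F_{v'}$.

### 8.2 Proof of Theorem 15(a)

**The gadget.** Let $b=\lceil24/\eta\rceil$, $\ell=2c$, $m=b\ell$ and $k=\binom m\ell$. Let $G=\mathbb Z_{4k}^k$, with coordinates indexed by the $\ell$-subsets $T\subset[m]$. Let $G_i$ be the subgroup of vectors vanishing at all $T\ni i$. Give $\hat G=\prod_{i=1}^mG_i$ the Hamming metric on its $m$ components, and let $\varphi$ sum the components. Scaled indicator vectors embed $\hat G$ isometrically in $\ell_1^{m|G|}$.

Under $\mathbb P_0$, the label $v$ is uniform, and $v'$ is $v$ plus a uniform element of $G_i$ for a uniform $i\in[m]$. The first gadget property is immediate.

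If $z$ has at most $\ell$ nonzero components, then $\varphi(z)$ vanishes at any $T$ containing their indices. Independent labels differ in every coordinate with probability at least $3/4$. This gives the second property.

The quantities $\ln s_0$, $\ln d_0$ and $\lambda_0=24b\ln|G|$ are all at most $b^{O(c)}$. For small $\gamma$, they are at most $\frac12\ln s$.

**An entropy inequality.** For a law $\nu\ll\mathbb P_0$, let $D_{12}=\mathrm{KL}(\nu\|\mathbb P_0)$. Let $D_1,D_2$ be the divergences of its two marginals from $\mu_0$. We claim that
$$D_2\le\eta D_1+\lambda_0(D_{12}-D_1).\tag{7}$$

Write the density of $\nu$ as $f(v)g(v,v')$ with $\mathbf E[g\mid v]=1$, and note that $f\le|G|$. Put $\psi(y)=y\ln y-y+1$ and $\Psi(y)=|y|\ln(1+|y|)$. Then
$$D_1=\mathbf E\psi(f),\qquad D_2=\mathbf E\psi(\mathbf E[fg\mid v']),\qquad D_{12}-D_1=\mathbf E[f\psi(g)].$$
The function $\Psi$ is convex and satisfies $\Psi(y+y')\le2\Psi(y)+2\Psi(y')$. Also, $\frac12\Psi(y)\le\psi(1+y)\le2\Psi(y)$ for $y\ge-1$. Splitting $fg-1=(f-1)+f(g-1)$ and using Jensen's inequality, we get
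$$D_2\le8\,\mathbf E\psi(\mathbf E[f\mid v'])+4\,\mathbf E\Psi(f(g-1)).\tag{8}$$

The function $\mathbf E[f\mid v']$ is the average over $i$ of the marginal density of $f$ on the coordinates $T\ni i$. Each coordinate occurs for a $1/b$ fraction of the indices $i$. Convexity and Shearer's inequality therefore bound the first expectation in (8) by $D_1/b$.

For the second expectation, let $y=|g-1|$ and consider three cases.

- If $f\le2$, then $\Psi(fy)\le2f\Psi(y)$.
- If $f>2$ and $y\le1/b$, then $\Psi(fy)\le\frac fb\ln f\le\frac2b\Psi(f-1)$.
- If $f>2$ and $y>1/b$, then $\ln(1+fy)\le\ln|G|+\ln(1+y)$ and $\ln(1+y)\ge1/(2b)$. So $\Psi(fy)\le3b\ln|G|\cdot f\Psi(y)$.

The second expectation is thus at most $\frac4bD_1+6b\ln|G|\,(D_{12}-D_1)$. Substituting into (8) proves (7).

**Products.** Rewrite (7) as $D_2+(\lambda_0-\eta)D_1\le\lambda_0D_{12}$. This inequality extends to $\mathbb P_0^{\otimes t}$: apply it to each copy conditioned on both labels of all earlier copies, and sum using the chain rule. The additional conditioning only increases the left side, by convexity.

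Now let $\nu$ be $\mathbb P$ conditioned on $A\times B$. Then $D_1\ge\ln(1/\mu(A))$, $D_2\ge\ln(1/\mu(B))$ and $D_{12}=\ln(1/\mathbb P(A\times B))$. This gives (6) with exponent $\lambda_0$, and hence with exponent $\ln s$. ∎

### 8.3 Proof of Theorem 15(b)

We use a distribution on $\ell_\infty$ with doubly exponential tails, in the style of [ACP08, KP12]. We embed it in EMD by a construction inspired by the connection between locally testable codes and Cayley graphs [GVZ14].

**The distribution.** Let $h=4c+1$, $K=3/\eta$ and $\delta_i=\delta^{K^i}$, where $\delta>0$ is small in terms of $\eta$. On $\{0,\dots,h\}^2$, give mass $\delta_i$ to each of $(i,i-1)$ and $(i-1,i)$ for $1\le i\le h$. Give the remaining mass, which is at least $1-\delta$, to $(0,0)$.

Let $\mathbb P_0$ be the product of $m=\lceil4/\delta_h\rceil$ copies of this law. Paired labels differ by at most $1$ in each coordinate. Independent labels take the values $(h,0)$ in some coordinate with probability at least $1-e^{-2}>3/4$.

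Put $\lambda=1+\eta$, and consider a single coordinate $(X,X')$. Let $f,g$ have mean zero and unit $L_\lambda$ norm. Then $|f(i)|\le\delta_i^{-1/\lambda}$ for all $i\ge0$. The zero mean and Hölder's inequality also give $|f(0)|\le2\delta^{\eta/\lambda}$. The same bounds hold for $g$, so
$$\mathbf E f(X)g(X')\le4\delta^{2\eta/\lambda}+2\sum_{i\ge1}\delta_i^{\eta/\lambda}\delta_{i-1}^{-1/\lambda}\le4\delta^\eta+2\sum_{i\ge1}\delta_{i-1}\le\eta.$$
Ricard and Xu [RX16] proved that, for every $f$ and $1<\lambda\le2$,
$$\|f\|_\lambda^2\ge(\mathbf Ef)^2+(\lambda-1)\|f-\mathbf Ef\|_\lambda^2.$$
By Cauchy–Schwarz, arbitrary $f,g$ therefore satisfy
$$\mathbf Ef(X)g(X')\le\mathbf Ef\,\mathbf Eg+\eta\|f-\mathbf Ef\|_\lambda\|g-\mathbf Eg\|_\lambda\le\|f\|_\lambda\|g\|_\lambda.$$
This inequality extends to products by applying it to one coordinate at a time. For indicators it reads $\mathbb P(A\times B)^\lambda\le\mu(A)\mu(B)$, which is (6).

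**The embedding.** Choose a prime $k\in[2h,4h]$ and let $G=\mathbb Z_k^m$. Let $\Phi$ be the set of affine functions $G\to\mathbb Z_k$. For $g\in\{0,1\}^m$, define $e_g\in\mathbb Z_k^\Phi$ by
$$e_g(\phi)=\mathbf 1\{\phi(g)=0\}=1-\phi(g)^{k-1},$$
and let $\hat G$ be the span of these vectors. Each is a polynomial of degree at most $k-1$ in the coefficients of $\phi$. So $\dim\hat G\le(m+2)^{k-1}$.

Give $z\in\hat G$ the length $\|z\|=\frac k2\mathbf E_\phi|z(\phi)|$, where $|\cdot|$ is the distance to $0$ on the cycle $\mathbb Z_k$. The cycle embeds isometrically in $\ell_1^k$, so $\hat G$ embeds isometrically with $d_0=k^{m+2}$. Note that $\|e_g\|=1/2$.

Let $\xi_i\in\Phi$ be the $i$-th coordinate function. For every $\phi$,
$$\sum_{a\in\mathbb Z_k}e_g(\phi+a\xi_i)=g_i\pmod k.$$
Indeed, exactly one term is $1$ when $g_i=1$, and all $k$ terms are equal when $g_i=0$. By linearity, the formula $\varphi(z)_i=\sum_az(\phi+a\xi_i)$ does not depend on $\phi$. It defines a surjective homomorphism with $\varphi(e_g)=g$.

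The triangle inequality, averaged over $\phi$, gives $|\varphi(z)_i|\le2\|z\|$. So if two labels differ by $h$ in a coordinate, their fibers are at distance at least $h/2>2c$. The difference of two paired labels is $\varphi(e_g-e_{g'})$ for some $g,g'$, and $\|e_g-e_{g'}\|\le1$. Both gadget properties follow.

Finally, $\ln\ln(s_0d_0)=O(k\ln m)\le2^{O_\eta(c)}$. For small $\gamma$ and $c\le\gamma\log\log\log s$, this gives $s_0,d_0\le\sqrt s$. ∎

## 9 From Predictable Hashing to Near Neighbors: Proof of Theorem 4

Build a tree by drawing a split of $P$, storing its pivots and prediction rule, and recursing independently on each nonempty bucket. A node at depth $i$ holds at most $n/S^i$ points, so the depth is at most $\log_Sn$. The nodes at each depth hold disjoint sets, which gives the preprocessing bound.

For a query $q$, define the *score* of a node as the product of the predicted probabilities along the path from the root. The query visits every node of score at least $n^{-10\rho}$. It computes its distance to the pivots of these nodes, and returns one within distance $7J+1$ if there is one.

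Scores never increase along a path, and they sum to at most $1$ at each depth. So a search from the root finds these nodes, and there are at most $n^{10\rho}$ of them at each depth. This gives the query time.

Let $(x,q)$ be a close pair. The path of $x$ ends at a node where $h(x)=*$, and some pivot of that node is within distance $7J+1$ of $q$. Only the first $\lfloor\log_Sn\rfloor$ splits on the path can put $x$ in a bucket. Conditioned on the earlier splits, each has expected cost at most $\rho\ln S$. The total cost is therefore nonnegative with expectation at most $\rho\ln n$. By Markov's inequality, it is at most $10\rho\ln n$ with probability at least $9/10$. In that case the query visits the last node on the path. ∎
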